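\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Random descent paths and exactness]{Random descent paths and exactness for complexes of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
Let $G$ be a countable group acting on a countable CAT(0) simplicial complex with finitely many shapes, of any dimension and not necessarily locally finite. We prove that $G$ is exact if and only if its vertex stabilisers are exact, and that the same holds for coarse embeddability into a Hilbert space. We prove both statements also for finite-dimensional systolic complexes and for Garside lattices of finite height. It follows that all Euclidean Artin groups and all even Artin groups are exact. The main tool is a lemma on random paths resembling the tail equivalence that Przytycki and Sabok found for unicorn paths.
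\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A countable group is \emph{exact} if it admits a topologically amenable action on a nonempty compact Hausdorff space or, equivalently, if it has Yu's property~A \cite{HR,Oza1}. It is \emph{coarsely embeddable} if, equipped with a proper right-invariant metric, it embeds coarsely into a Hilbert space. Exact groups are coarsely embeddable, and coarsely embeddable groups satisfy the Novikov conjecture \cite{Yu,STY}. Both properties pass from the vertex stabilisers of an action on a tree to the entire group \cite{Dyk,Tu,DG1}. We settle the problem of whether the tree can be replaced here by a nonpositively curved complex of arbitrary finite dimension.

Let $V$ be a nonempty countable set of one of the following types (for the definitions, see Section~\ref{sec:rules}):
\begin{enumerate}[(I)]
\item the vertex set of a CAT(0) simplicial complex, piecewise Euclidean or piecewise hyperbolic, with finitely many shapes,
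\item the vertex set of a finite-dimensional systolic complex,
\item a Garside lattice of finite height.
\end{enumerate}
We never assume local finiteness, and our actions need not be proper or cocompact.

\begin{thm}
\label{thm:main}
Let $G$ be a countable group acting by automorphisms on $V$ of type \emph{(I)}, \emph{(II)}, or \emph{(III)}. Then $G$ is exact if and only if the stabiliser of each $v\in V$ is exact. Furthermore, $G$ is coarsely embeddable if and only if the stabiliser of each $v\in V$ is coarsely embeddable.
\end{thm}

In the language of complexes of groups \cite[III.$\mathcal C$]{BH}, type (I) gives the following.

\begin{cor}
\label{cor:complex}
The fundamental group of a nonpositively curved complex of countable groups, over a finite connected piecewise Euclidean or piecewise hyperbolic complex, is exact (resp.\ coarsely embeddable) if and only if all the local groups are exact (resp.\ coarsely embeddable).
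\end{cor}

Types (I) and (III) apply to Artin groups, which we always take to be finitely generated.

\begin{cor}
\label{cor:Artin}
An Artin group is exact, and hence satisfies the Novikov conjecture, provided that
\begin{enumerate}[\upshape(a)]
\item it is of Euclidean type, or
\item the Moussong metric on its Deligne complex is \emph{CAT(0)}.
\end{enumerate}
\end{cor}

Charney and Davis conjectured that (b) always holds \cite{CD}. Charney proved it for the \emph{locally reducible} Artin groups \cite{Cha}, in which every irreducible spherical standard parabolic subgroup has rank $\leq 2$. These occur in all dimensions. They include the $2$-dimensional Artin groups and all Artin groups with no label equal to~$3$, in particular the even ones. For (a), we know of no earlier proof in the types $\widetilde F_4,\widetilde E_6,\widetilde E_7,\widetilde E_8$.

We will obtain Theorem~\ref{thm:main} from a statement with no hypothesis on the stabilisers, which is a form of the relative property~A of \cite{JOR}. By $\Prob(F)\subset\ell^1(V)$ we denote the set of probability measures supported in $F\subseteq V$.

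\begin{thm}
\label{thm:relative}
Let $G$ and $V$ be as in Theorem~\ref{thm:main}. For each finite $E\subseteq G$ and each $\eps>0$, there is a finite set $F\subseteq V$ and a map $\zeta\colon G\to\Prob(F)$ satisfying $\|s\zeta_g-\zeta_{sg}\|_1<\eps$ for all $s\in E$ and $g\in G$.
\end{thm}

\subsection{Exactness and nonpositive curvature}
For actions with infinite stabilisers, the exactness part of Theorem~\ref{thm:main} was known in the presence of walls or of negative curvature. Guentner and Niblo proved it for finite-dimensional CAT(0) cube complexes \cite{GN}, building on \cite{BCGNW}, and deduced that Artin groups of type FC are exact. Horbez and Huang proved it for piecewise hyperbolic CAT($-1$) complexes with finitely many shapes \cite{HH}, and deduced that $2$-dimensional Artin groups of hyperbolic type are exact. Ozawa proved its analogue for cocompact actions on fine hyperbolic graphs \cite{Oza2}, and Dadarlat and Guentner treated the coarse embeddability of relatively hyperbolic groups \cite{DG2}. Complexes of groups whose development has finite asymptotic dimension were considered by Bell \cite{Bell}.

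For proper actions, Peteranderl has just shown that every CAT(0) group is exact \cite{Pet}, by constructing suitable partitions of unity on proper cocompact CAT(0) spaces. Corollary~\ref{cor:A} below is a statement of the same kind, and we claim no novelty for it in the proper cocompact CAT(0) case. Property~A for $2$-dimensional systolic complexes is due to Hoda and Osajda \cite{HO}. Blufstein, Chepoi, Gui, and Osajda proved it for uniformly locally finite fit systolic complexes \cite{BCGO1}, and they bounded the Assouad--Nagata dimension of systolic complexes with almost flat intervals \cite{BCGO2}.

In type (I) one cannot drop the finiteness of the set of shapes, since some non-exact groups act properly on infinite-dimensional CAT(0) cube complexes \cite{Osa}. One cannot weaken CAT(0) to contractible either, since some closed aspherical manifolds have non-exact fundamental groups \cite{Sap}. Moreover, property~A of the complex does not suffice by itself. By an observation of Osin recorded in \cite[\S1]{Oza2}, there is a non-exact boundedly generated group, and such a group acts on a bounded graph with cyclic stabilisers.

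\subsection{Paths and their tails}
Our scheme of proof has a loose parallel in the work of Przytycki and Sabok \cite{PS}. They showed that the action of the mapping class group on the boundary of the arc graph is hyperfinite, and this gave them a new proof of the exactness of that group. The arc graph is not locally finite. They overcome this with two facts: infinite unicorn paths are characterised by a local condition \cite[Lem~3.3]{PS}, and, up to a finite ambiguity, two such paths with a common target have a common tail \cite[Lem~3.4]{PS}.

Geodesics in a flat do not have common tails. We therefore use a random local rule. In type (I), to go from a vertex $p$ to a vertex $x$, we follow the geodesic for a fixed time, jump to a random vertex of the simplex that we have reached, and repeat. Moving $x$ by a bounded amount changes the law of a step taken at distance $t$ from $x$ by $O(1/t)$. These errors are not summable, but their squares are. Since the rule is local, it is the squares that add up. Consequently, the random paths from $p$ to two nearby vertices can be coupled so that with high probability they coincide until they get close to their targets. Read backwards, they have a common tail.

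The addition of squares is the mechanism of Kakutani's theorem on product measures \cite{Kak}, and for adaptively chosen steps it is familiar from differential privacy \cite{DRV}. A randomised combing was used earlier by Mineyev for hyperbolic groups \cite{Min}.

The tails lie in balls, which may be infinite. We compactify the balls using distance functions, and assign to each limit function a canonical centre in $\Prob(V)$. Limits of distance functions play a similar role in~\cite{HH}.

\smallskip

\textbf{Organisation.} In Section~\ref{sec:rules} we construct the local rules. Section~\ref{sec:key} contains the two main lemmas, one on the tails of random paths and one on centres. We combine them in Section~\ref{sec:exact} to prove Theorems~\ref{thm:relative} and~\ref{thm:main}. Corollaries~\ref{cor:complex} and~\ref{cor:Artin} are deduced in Section~\ref{sec:Artin}.

\section{Descent rules}
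\label{sec:rules}

All Hilbert spaces are real. We write $\|\cdot\|$ for the $\ell^2$ norm and $e_v$ for the standard basis vectors. We will repeatedly use that nonzero vectors $a,b$ satisfy
\begin{equation}
\label{eq:normalise}
\left\|\frac{a}{\|a\|}-\frac{b}{\|b\|}\right\|\leq \frac{2\|a-b\|}{\|a\|}.
\end{equation}

\begin{defin}
Let $d$ be a metric on $V$. A \emph{descent rule} with constant $C\geq 1$ assigns to each pair $p,x\in V$ with $d(p,x)\geq C$ a finitely supported unit vector $\xi(p,x)\in\ell^2(V)$ with nonnegative entries, so that
\begin{enumerate}[(D1)]
\item each $q$ in the support of $\xi(p,x)$ satisfies $d(q,x)\leq d(p,x)-1$, and
\item $\|\xi(p,x)-\xi(p,y)\|\leq C\,d(x,y)/d(p,x)$ whenever both vectors are defined.
\end{enumerate}
\end{defin}

For each of the three types we will now specify a metric on $V$, invariant under automorphisms, and a descent rule.

\subsection{CAT(0) complexes}
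Let $X$ be a connected simplicial complex built of Euclidean simplices, or of compact hyperbolic simplices, glued along faces by isometries. We assume that $X$ has \emph{finitely many shapes}, i.e.\ finitely many isometry types of simplices. The distance $d$ between two points of $X$ is the infimum of the lengths of the paths joining them that are concatenations of finitely many segments, each in one simplex. This is a complete geodesic metric \cite[Thm~I.7.19]{BH}. In type (I), we assume that $d$ is CAT(0), and we restrict it to the vertex set $V$. An \emph{automorphism} is a simplicial automorphism of $X$ that is isometric on each simplex.

For $z\in X$, let $\lambda(z)\in\Prob(V)$ be the vector of its barycentric coordinates. In a hyperbolic simplex, these are obtained by writing $z$ as a linear combination of the vertices in the hyperboloid model, and rescaling the coefficients to have sum~$1$. The map $\lambda$ is equivariant. Both $\lambda$ and $u=\lambda/\|\lambda\|$ are smooth on each closed simplex. Since there are finitely many shapes, for some $A\geq 1$ they are $A$-Lipschitz maps into $\ell^2(V)$ on each simplex. By the definition of $d$, they are $A$-Lipschitz on $X$.

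\begin{lemma}
\label{lem:ruleI}
Each $V$ of type \emph{(I)} has a descent rule.
\end{lemma}

\begin{proof}
Choose $r$ so that all simplices have diameter $\leq r-1$, and let $C=2Ar$. For $d(p,x)\geq C$, let $z_x$ be the point at distance $r$ from $p$ on the geodesic from $p$ to $x$. Set $\xi(p,x)=u(z_x)$. Each $q$ in its support lies in a common simplex with $z_x$, so $d(q,x)\leq (r-1)+d(p,x)-r$. This is (D1). Applying \eqref{eq:normalise} in the Euclidean comparison triangle for $pxy$, we get $d(z_x,z_y)\leq 2r\,d(x,y)/d(p,x)$. This implies (D2).
\end{proof}

\subsection{Systolic complexes}
A flag simplicial complex $X$ is \emph{systolic} if it is connected and simply connected, and its vertex links have no induced cycles of length $4$ or $5$ \cite{Che,JS}. In type (II), the metric $d$ on $V$ is the edge-path metric, and \emph{automorphisms} are simplicial automorphisms. We fix $n\geq 1$ with $\dim X\leq n$. The $1$-skeleton of $X$ is a bridged graph \cite{Che}, so it has the following standard properties (see \cite[\S2.2]{BCGO2} for references).
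\begin{enumerate}[(S1)]
\item There are no induced cycles of length $4$ or $5$.
\item A geodesic edge-path with endpoints in a ball lies in that ball.
\item If adjacent vertices $a,b$ are both at distance $k\geq 1$ from a vertex $x$, then they have a common neighbour at distance $k-1$ from $x$.
\end{enumerate}
Let $\pi_p(x)$ be the set of the neighbours of $p$ at distance $d(p,x)-1$ from~$x$. It is empty only for $x=p$. By (S2), its elements are pairwise adjacent. Together with $p$ they span a simplex, so $|\pi_p(x)|\leq n$.

\begin{lemma}
\label{lem:projections}
Let $V$ be of type \emph{(II)} and let $p,x,y\in V$.
\begin{enumerate}[\upshape(a)]
\item If $d(x,y)<d(p,x)$, then $\pi_p(x)$ intersects $\pi_p(y)$.
\item If $d(x,y)<d(p,x)-1$, then no vertex of $\pi_p(x)\setminus\pi_p(y)$ is adjacent to a vertex of $\pi_p(y)\setminus\pi_p(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $B$ be the ball of radius $d(p,x)-1$ about $x$. Then $y\in B$ and $p\notin B$, and $\pi_p(x)$ is the set of the neighbours of $p$ in $B$. Choose $q\in\pi_p(x)$ with minimal $k=d(q,y)$. By (S2), no geodesic from $q$ to $y$ contains $p$, so $d(p,y)\neq k-1$. If $d(p,y)=k$, then by (S3) there is a common neighbour $z$ of $p$ and $q$ with $d(z,y)=k-1$. By (S2) we have $z\in B$, which contradicts the choice of $q$. Thus $d(p,y)=k+1$, and so $q\in\pi_p(y)$.

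(b) Suppose that $a\in\pi_p(x)\setminus\pi_p(y)$ and $a'\in\pi_p(y)\setminus\pi_p(x)$ are adjacent. Applying (a) twice, we find $b\in\pi_p(x)\cap\pi_p(y)$ and $w\in\pi_b(x)\cap\pi_b(y)$. The vertex $b$ is adjacent to $a$ and to $a'$. By (S3), there is $z\in\pi_b(x)$ adjacent to $a$, and $z'\in\pi_b(y)$ adjacent to $a'$. The vertices $w,z,z'$ are at distance $2$ from $p$, so they are distinct from $a,a'$.

Since $a\notin\pi_p(y)$, the vertex $a$ has no neighbour in $\pi_b(y)$. Thus $a$ is adjacent neither to $w$ nor to $z'$. Symmetrically, $a'$ is adjacent neither to $w$ nor to $z$. In particular, $w,z,z'$ are pairwise distinct, and so $w$ is adjacent to $z$ and to $z'$. If $z,z'$ are adjacent, then $azz'a'$ is an induced cycle. Otherwise $azwz'a'$ is an induced cycle. Both contradict (S1).
\end{proof}

\begin{lemma}
\label{lem:ruleII}
Each $V$ of type \emph{(II)} has a descent rule.
\end{lemma}

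\begin{proof}
Let $w(p,x)\in\ell^2(V)$ be the vector whose entry at $q$ is the distance from $x$ to the set $\{y\in V: q\notin\pi_p(y)\}$, which contains $p$. The support of $w(p,x)$ is $\pi_p(x)$, and each entry is $1$-Lipschitz in $x$. Hence
\[
\|w(p,x)-w(p,y)\|\leq\sqrt{2n}\,d(x,y).
\]

Suppose that $t=d(p,x)\geq 5$. If $y,y'$ are at distance $\leq t/4$ from~$x$, then $d(y,y')\leq t/2<d(p,y)-1$. Since the elements of $\pi_p(x)$ are pairwise adjacent, Lemma~\ref{lem:projections}(b) shows that one of the sets $\pi_p(x)\cap\pi_p(y)$ and $\pi_p(x)\cap\pi_p(y')$ contains the other. By Lemma~\ref{lem:projections}(a), these finite sets are nonempty. Consequently, some vertex $q$ lies in $\pi_p(y)$ for all $y$ at distance $\leq t/4$ from~$x$, and so $\|w(p,x)\|\geq t/4$. By \eqref{eq:normalise}, the vectors $\xi=w/\|w\|$ form a descent rule with constant $8\sqrt{2n}$.
\end{proof}

\subsection{Garside lattices}
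A \emph{Garside lattice} is a lattice $(V,\leq)$ with an order automorphism $v\mapsto v+1$, whose powers we denote by $v\mapsto v+k$ for $k\in\Z$, such that $v\leq v+1$ for all $v$, and for all $u,v$ there is $k$ with $u\leq v+k$. It has \emph{finite height} if there is $n$ such that each chain in each interval $[v,v+1]$ has at most $n$ elements. The intervals themselves may be infinite. An \emph{automorphism} is an order automorphism commuting with $v\mapsto v+1$. As in \cite{Hae}, we use the metric
\[
d(u,v)=\min\{k\geq 0: v-k\leq u\leq v+k\}.
\]

\begin{rem}
\label{rem:chains}
Each chain in $[v,v+k]$ has at most $n^k$ elements. This follows by induction on $k$. Indeed, the map $u\mapsto u\wedge(v+k)$ sends a chain in $[v,v+k+1]$ to a chain in $[v,v+k]$. If it sends $u$ to $m$, then $m\leq u\leq (u+1)\wedge(v+k+1)=m+1$. Thus on a chain it is at most $n$-to-one.
\end{rem}

\begin{lemma}
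\label{lem:ruleIII}
Each $V$ of type \emph{(III)} has a descent rule.
\end{lemma}

\begin{proof}
Fix $p\in V$. For $x\in V$ and $k\in\Z$, let
\[
q_k(x)=(p+1)\wedge\big((p-1)\vee(x+k)\big)\in[p-1,p+1].
\]
This is nondecreasing in $k$ and in $x$. By Remark~\ref{rem:chains}, for each $x$ it takes at most $n^2$ values. For $t=d(p,x)\geq 1$, let
\[
w(p,x)=\sum_{|k|<t}e_{q_k(x)}.
\]
This vector has $\ell^1$ norm $2t-1$ and at most $n^2$ nonzero entries, so $\|w(p,x)\|\geq t/n$. For $|k|<t$, the inequalities $x-t\leq p\leq x+t$ give
\[
x-(t-1)\leq(p+1)\wedge(x+k)\leq q_k(x)\leq(p-1)\vee(x+k)\leq x+(t-1).
\]
Thus the support of $w(p,x)$ is as required in (D1).

Let $y\neq p$ and $\delta=d(x,y)$. We have $q_{k-\delta}(x)\leq q_k(y)\leq q_{k+\delta}(x)$. Hence $q_k(y)=q_k(x)$ unless $q_{k-\delta}(x)\neq q_{k+\delta}(x)$, and the latter happens for at most $2\delta(n^2-1)$ values of $k$. Moreover, the ranges of summation for $x$ and for $y$ differ by at most $2\delta$ values of $k$. Consequently,
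\[
\|w(p,x)-w(p,y)\|\leq 4\delta(n^2-1)+2\delta\leq 4n^2\delta.
\]
By \eqref{eq:normalise}, the vectors $\xi=w/\|w\|$ form a descent rule with constant $8n^3$.
\end{proof}

\section{Key lemmas}
\label{sec:key}

Let $V$ be of type (I), (II), or (III). We fix a basepoint $o\in V$ and a descent rule $\xi$ with constant $C$.

\subsection{Tails}
Let $L\geq C$ be an integer. We will stop our paths at a random moment, after they get within distance $2L$ of the target. Let $\alpha\colon[0,\infty)\to[0,\frac\pi2]$ be equal to $\frac\pi2$ on $[0,L]$, equal to $0$ on $[2L,\infty)$, and affine on $[L,2L]$. For $p,x\in V$ at distance $t$, define the unit vector
\[
\Phi_{p,x}=\sin\alpha(t)\,e_*+\cos\alpha(t)\,\xi(p,x)\in\ell^2(V\sqcup\{*\}),
\]
where for $t\leq L$ the second term is understood to be $0$.

\begin{defin}
\label{def:path}
The \emph{random descent path} from $p$ to $x$ is the Markov chain starting at $p$ that, being at $q$, stops with probability $\Phi_{q,x}(*)^2$ and moves to $q'\in V$ with probability $\Phi_{q,x}(q')^2$. We denote its law by $P(p,x)$.
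\end{defin}

By (D1), the path stops after at most $d(p,x)$ steps. Thus $P(p,x)$ is a finitely supported probability measure on the set of finite sequences in $V$. It is the pointwise square of the unit vector $\Psi_{p,x}$ that is supported on the sequences with $p_0=p$, and is given there by
\begin{equation}
\label{eq:local}
\Psi_{p,x}(p_0,\ldots,p_k)=\Phi_{p_0,x}(p_1)\cdots\Phi_{p_{k-1},x}(p_k)\,\Phi_{p_k,x}(*).
\end{equation}

The following lemma resembles the tail equivalence of \cite[Lem~3.4]{PS}. The essential point is that the bound does not depend on $p$.

\begin{lemma}
\label{lem:tails}
For all $p,x,y\in V$, we have
\[
\|P(p,x)-P(p,y)\|_1\leq\frac{4(C+5)\,d(x,y)}{\sqrt L}.
\]
\end{lemma}

\begin{proof}
Fix $x,y$ and let $\delta=d(x,y)$. We claim that for each $p\in V$ we have
\begin{equation}
\label{eq:step}
\|\Phi_{p,x}-\Phi_{p,y}\|\leq\frac{(C+5)\,\delta}{\max\{d(p,x),L\}}.
\end{equation}
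Let $t=d(p,x)$ and $t'=d(p,y)$, so that $|t-t'|\leq\delta$. If $t\leq 3L$, then we use $|\alpha(t)-\alpha(t')|\leq\frac{\pi\delta}{2L}$. If $t>3L$, then either $\alpha(t)=\alpha(t')=0$, or $\delta>t-2L>t/3$. In all the cases, since $\frac{3\pi}2<5$, we obtain
\[
|\alpha(t)-\alpha(t')|\leq\frac{5\delta}{\max\{t,L\}}.
\]
If $t\leq L$ or $t'\leq L$, then one of $\Phi_{p,x},\Phi_{p,y}$ equals $e_*$, and the angle between them is $|\alpha(t)-\alpha(t')|$. Otherwise, replace $\xi(p,y)$ by $\xi(p,x)$ in the formula for $\Phi_{p,y}$. By (D2), this moves $\Phi_{p,y}$ by at most $C\delta/t$, to a unit vector at angle $|\alpha(t)-\alpha(t')|$ from $\Phi_{p,x}$. This proves \eqref{eq:step}.

Let $I(p)=\langle\Psi_{p,x},\Psi_{p,y}\rangle\in[0,1]$. Grouping the sequences in \eqref{eq:local} according to their first step, we get
\[
I(p)=\Phi_{p,x}(*)\Phi_{p,y}(*)+\sum_{q\in V}\Phi_{p,x}(q)\Phi_{p,y}(q)\,I(q).
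\]
Since $\Phi_{p,x}$ and $\Phi_{p,y}$ are unit vectors, this can be rewritten as
\[
1-I(p)=\tfrac12\|\Phi_{p,x}-\Phi_{p,y}\|^2+\sum_{q\in V}\Phi_{p,x}(q)\Phi_{p,y}(q)\,\big(1-I(q)\big).
\]
The coefficients $\Phi_{p,x}(q)\Phi_{p,y}(q)$ are nonnegative and have sum $\leq 1$. By (D1), they vanish unless $d(q,x)\leq d(p,x)-1$. Thus \eqref{eq:step} and induction on $\lfloor d(p,x)\rfloor$ give
\[
1-I(p)\leq\frac{(C+5)^2\delta^2}{2}\sum_{k=0}^{\lfloor d(p,x)\rfloor}\frac1{\max\{k,L\}^2}.
\]
The last sum is at most $\frac{L+1}{L^2}+\frac1L\leq\frac3L$. Consequently,
\[
\|\Psi_{p,x}-\Psi_{p,y}\|^2=2\big(1-I(p)\big)\leq\frac{3(C+5)^2\delta^2}{L}.
\]
By the Cauchy--Schwarz inequality, we have
\[
\|\Psi_{p,x}^2-\Psi_{p,y}^2\|_1\leq\|\Psi_{p,x}+\Psi_{p,y}\|\,\|\Psi_{p,x}-\Psi_{p,y}\|\leq 2\|\Psi_{p,x}-\Psi_{p,y}\|,
\]
and the lemma follows since $2\sqrt3<4$.
\end{proof}

\begin{cor}
\label{cor:A}
For each $R\geq 0$ and $\eps>0$, there is $r>0$ and a map $\mu\colon V\to\Prob(V)$ such that each $\mu_x$ is supported in the ball of radius $r$ about $x$, and $\|\mu_x-\mu_y\|_1\leq\eps$ whenever $d(x,y)\leq R$.
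\end{cor}

\begin{proof}
Choose $L$ with $4(C+5)R\leq\eps\sqrt L$, and set $r=2L$. Let $\mu_x$ be the law of the last vertex of the random descent path from $o$ to $x$. Since pushing measures forward does not increase their $\ell^1$ distance, it suffices to apply Lemma~\ref{lem:tails}.
\end{proof}

\subsection{Centres}
Let $Y=X$ in type (I), and $Y=V$ in types (II) and (III). Since $V$ is countable, the metric space $Y$ is separable. We identify each $v\in V$ with the function $d(\cdot,v)\in\R^Y$, where $\R^Y$ carries the product topology. An automorphism $g$ acts on $\R^Y$ by the homeomorphism $h\mapsto h\circ g^{-1}$, which extends its action on $V$.

Let $H_r\subset\R^Y$ be the closure of $\{v\in V: d(o,v)\leq r\}$. By Tychonoff's theorem, $H_r$ is compact. It consists of $1$-Lipschitz functions on a separable space, so it is metrisable. We have $gH_r\subseteq H_{r+d(o,go)}$, so the automorphisms act on $H=\bigcup_rH_r$. A map into $\Prob(V)$ is \emph{Borel} if all its coordinates are Borel.

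\begin{lemma}
\label{lem:centres}
There is a map $c\colon H\to\Prob(V)$ that is equivariant under all automorphisms, and Borel on each $H_r$.
\end{lemma}

\begin{proof}
Let $h\in H_r$ be the pointwise limit of a sequence $d(\cdot,x_i)$, where $x_i\in V$ and $d(o,x_i)\leq r$. Let $m=\inf h\geq 0$. We will define $c(h)$ in terms of $h$ alone, which will make the equivariance immediate. Note that in types (II) and (III) the metric is integer-valued, so for each $v$ we have $d(v,x_i)=h(v)$ for all $i$ sufficiently large.

\smallskip

\emph{Type \emph{(I)}.} We use the classical asymptotic centre. If $w$ is the midpoint of $y,y'\in X$, then the CAT(0) inequality gives in the limit
\[
m^2\leq h(w)^2\leq\tfrac12h(y)^2+\tfrac12h(y')^2-\tfrac14d(y,y')^2.
\]
Hence every sequence on which $h$ tends to $m$ is Cauchy. Since $X$ is complete, all such sequences converge to the unique point $z(h)$ at which $h$ equals $m$. Set $c(h)=\lambda(z(h))$.

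Let $(y_j)$ be a dense sequence in $X$. Then $m=\inf_jh(y_j)$ is a Borel function of $h$. Hence the first term $z_k(h)$ of this sequence at which $h<m+\frac1k$ is also a Borel function of $h$. Thus $z=\lim_kz_k$ is Borel, and so is~$c$.

\smallskip

\emph{Type \emph{(II)}.} We claim that the nonempty set $M=h^{-1}(m)$ is finite. Its diameter is at most $2m$. By (S2) applied to the balls of radius $m$ about the $x_i$, each geodesic with endpoints in $M$ lies in $M$. Thus if $M$ is infinite, then $m\geq 1$ and some $w\in M$ has infinitely many neighbours in~$M$. By Ramsey's theorem, since $X$ is finite-dimensional, we can find among them pairwise non-adjacent $u_0,\ldots,u_n$.

For $i$ sufficiently large, all of $w,u_0,\ldots,u_n$ are at distance $m$ from~$x_i$. By (S3), each $u_j$ has a neighbour in $\pi_w(x_i)$. Since $|\pi_w(x_i)|\leq n$, some $z_i\in\pi_w(x_i)$ is adjacent to two of the $u_j$. By (S1), the common neighbours of two non-adjacent vertices are pairwise adjacent, so there are finitely many of them. Hence some vertex $z$ equals $z_i$ for infinitely many $i$. Then $h(z)=m-1$, and this contradiction proves the claim.

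Let $c(h)$ be the uniform measure on $M$. For each $v$, the condition $v\in M$ says that $h(v)\leq h(u)$ for all $u$, which is a closed condition on~$h$. Since $V$ is countable, $c$ is Borel.

\smallskip

\emph{Type \emph{(III)}.} Let $M=\{v-h(v): v\in V\}$. For each $v$ and for $i$ sufficiently large, we have $v-h(v)\leq x_i\leq o+r$. Consider the joins of the finite subsets of $M$ that contain $o-h(o)$. They lie in $[o-h(o),o+r]$, so by Remark~\ref{rem:chains} one of them is maximal. This element $z(h)$ is the least upper bound of $M$. Set $c(h)=e_{z(h)}$.

For each $u$, the condition $z(h)\leq u$ says that $v-h(v)\leq u$ for all $v$, which is a closed condition on $h$. These countably many conditions determine $z(h)$, so $c$ is Borel.
\end{proof}

\section{Exactness}
\label{sec:exact}

Let $G$ and $V$ be as in Theorem~\ref{thm:main}. The left multiplication extends to an action of $G$ by homeomorphisms on its Stone--\v Cech compactification~$\beta G$.

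\begin{lemma}
\label{lem:Borel}
For each finite $E\subseteq G$ and each $\eps>0$, there is a Borel map $\theta\colon\beta G\to\Prob(V)$ satisfying $\|s\theta_\omega-\theta_{s\omega}\|_1\leq\eps$ for all $s\in E$ and $\omega\in\beta G$.
\end{lemma}

\begin{proof}
Choose $R\geq 0$ with $d(o,so)\leq R$ for all $s\in E$, and let $r,\mu$ be as in Corollary~\ref{cor:A}. For $g\in G$, let $\nu_g=g\mu_{g^{-1}o}$. This measure is supported in the ball of radius $r$ about $o$. For $s\in E$, we have $d(g^{-1}o,g^{-1}s^{-1}o)\leq R$, and so
\begin{equation}
\label{eq:nu}
\|s\nu_g-\nu_{sg}\|_1=\|\mu_{g^{-1}o}-\mu_{g^{-1}s^{-1}o}\|_1\leq\eps.
\end{equation}

We regard $\nu_g$ as a point of the space of Borel probability measures on~$H_r$, which is compact in the weak$^*$ topology. Then $\nu$ extends to a continuous map $\omega\mapsto\nu_\omega$ from $\beta G$ to that space. For $s\in E$, both $s\nu_\omega$ and $\nu_{s\omega}$ are measures on $H_{r+R}$. For each continuous $f\colon H_{r+R}\to[-1,1]$, the difference $\int f\,d(s\nu_\omega)-\int f\,d\nu_{s\omega}$ is continuous in $\omega$. By \eqref{eq:nu}, it is at most $\eps$ on $G$, and hence on the entire $\beta G$. Thus $s\nu_\omega-\nu_{s\omega}$ has total variation norm $\leq\eps$.

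Using the map $c$ from Lemma~\ref{lem:centres}, define $\theta_\omega=\int c\,d\nu_\omega$, where we integrate each coordinate. By monotone convergence, we have $\theta_\omega\in\Prob(V)$. On a compact metrisable space, the integral of a bounded Borel function is a Borel function of the measure \cite[Thm~17.24]{Kech}. Hence $\theta$ is Borel. Since $c$ is equivariant, we have
\[
s\theta_\omega-\theta_{s\omega}=\int c\,d(s\nu_\omega-\nu_{s\omega}),
\]
and this has $\ell^1$ norm $\leq\eps$.
\end{proof}

To pass to finite supports, we use the convexity argument from the proof of \cite[Prop~11]{Oza2}, which goes back to Anantharaman-Delaroche.

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
We can assume $E\neq\emptyset$. For a Borel map $\zeta\colon\beta G\to\Prob(V)$, let
\[
f_\zeta(\omega)=\sum_{s\in E}\|s\zeta_\omega-\zeta_{s\omega}\|_1.
\]
Let $\mathcal Z$ be the convex set of all continuous maps $\beta G\to\Prob(F)$, over all finite $F\subseteq V$. It suffices to find $\zeta\in\mathcal Z$ with $\max f_\zeta<\eps$.

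Suppose that there is no such $\zeta$. Since $f_\zeta(\omega)$ is convex in $\zeta$, the set of the functions in $C(\beta G,\R)$ that are bounded below by some $f_\zeta$ with $\zeta\in\mathcal Z$ is convex. It is disjoint from the open convex set $U=\{f:\max f<\eps\}$. By the Hahn--Banach theorem, these two sets are separated by a nonzero continuous functional that is bounded above on $U$. This functional is positive, because $U$ is closed under subtracting nonnegative functions. Normalising it, we obtain a Radon probability measure $m$ on $\beta G$ satisfying $\int f_\zeta\,dm\geq\eps$ for all $\zeta\in\mathcal Z$.

By Lemma~\ref{lem:Borel}, there is a Borel map $\theta$ with $f_\theta\leq\eps/2$. Let $m'=|E|m+\sum_{s\in E}sm$. By the triangle inequality, for each $\zeta\in\mathcal Z$ we have
\begin{equation}
\label{eq:approx}
\eps\leq\int f_\zeta\,dm\leq\frac\eps2+\int\|\zeta_\omega-\theta_\omega\|_1\,dm'(\omega).
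\end{equation}
However, the last integral can be made arbitrarily small. Indeed, for a finite $F\subseteq V$ containing $o$, let $\theta^F_\omega\in\Prob(F)$ be obtained from $\theta_\omega$ by moving all the mass outside $F$ to $o$. By dominated convergence, $\theta^F$ tends to $\theta$ in $L^1(m')$ as $F$ exhausts $V$. Since $m'$ is Radon, each $\theta^F$ is a limit in $L^1(m')$ of continuous maps $\beta G\to\R^F$. Composing them with a Lipschitz retraction $\R^F\to\Prob(F)$, we can assume that they lie in $\mathcal Z$. This contradicts \eqref{eq:approx}.
\end{proof}

\begin{defin}
Let $E\subseteq G$ be finite and let $\eps>0$. An \emph{$(E,\eps)$-map} is a map $\eta$ from $G$ to the unit sphere of a Hilbert space such that $\langle\eta_g,\eta_h\rangle\geq1-\eps$ whenever $gh^{-1}\in E$. It has \emph{finite width} if there is a finite $B\subseteq G$ with $\langle\eta_g,\eta_h\rangle=0$ whenever $gh^{-1}\notin B$. It \emph{decays} if for each $\delta>0$ there is a finite $B\subseteq G$ with $|\langle\eta_g,\eta_h\rangle|\leq\delta$ whenever $gh^{-1}\notin B$.
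\end{defin}

A countable group is exact if and only if for all $E,\eps$ it has an $(E,\eps)$-map of finite width (see \cite{Oza1} or \cite[Thm~5.1.6]{BO}). It is coarsely embeddable if and only if for all $E,\eps$ it has an $(E,\eps)$-map that decays \cite[Prop~2.1]{DG1}. We will glue such maps in the manner of \cite{DG2}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both properties pass to subgroups. Conversely, suppose that all the stabilisers $G_v$ are exact (resp.\ coarsely embeddable). Let $E\subseteq G$ be finite, let $0<\eps<1$, and let $F,\zeta$ be as in Theorem~\ref{thm:relative}.

Choose a set $F_0\subseteq F$ of representatives of the orbits in $GF$. For $v\in GF$, let $\bar v\in F_0$ represent its orbit, and choose $t_v\in G$ with $t_v\bar v=v$. For $g\in G$, we then have $\kappa(g,v)=t_{gv}^{-1}gt_v\in G_{\bar v}$. Let $T$ be the finite set $\{t_v: v\in F\}$. For each $u\in F_0$, choose a $(T^{-1}ET\cap G_u,\eps)$-map $\eta^u\colon G_u\to\mathcal H_u$ that has finite width (resp.\ decays). For $g\in G$, define the unit vector
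\[
\eta_g=\Big(\sqrt{\zeta_g(gv)}\;\eta^{\bar v}_{\kappa(g,v)}\Big)_{v\in GF}\in\bigoplus_{v\in GF}\mathcal H_{\bar v}.
\]
We have
\begin{equation}
\label{eq:glue}
\langle\eta_g,\eta_h\rangle=\sum_{v\in GF}\sqrt{\zeta_g(gv)\zeta_h(hv)}\;\big\langle\eta^{\bar v}_{\kappa(g,v)},\eta^{\bar v}_{\kappa(h,v)}\big\rangle.
\end{equation}
The square roots in \eqref{eq:glue} have sum $\leq 1$. They vanish unless $gv,hv\in F$, in which case
\[
\kappa(g,v)\kappa(h,v)^{-1}=t_{gv}^{-1}gh^{-1}t_{hv}\in T^{-1}gh^{-1}T.
\]

Suppose first that $g=sh$ with $s\in E$. Then each inner product appearing in \eqref{eq:glue} with a nonzero coefficient is $\geq 1-\eps$. Since $\zeta_h(hv)=(s\zeta_h)(gv)$, the sum of the coefficients is at least
\[
\sum_{w\in V}\min\{\zeta_{sh}(w),(s\zeta_h)(w)\}=1-\tfrac12\|\zeta_{sh}-s\zeta_h\|_1\geq1-\eps.
\]
Thus $\eta$ is an $(E,2\eps)$-map.

Secondly, let $\delta=0$ (resp.\ let $\delta>0$ be arbitrary). Since $F_0$ is finite, there is a finite $B\subseteq G$ such that $|\langle\eta^u_a,\eta^u_b\rangle|\leq\delta$ for all $u\in F_0$ and all $a,b\in G_u$ with $ab^{-1}\notin B$. If $gh^{-1}\notin TBT^{-1}$, then $T^{-1}gh^{-1}T$ is disjoint from $B$, and so \eqref{eq:glue} gives $|\langle\eta_g,\eta_h\rangle|\leq\delta$. Hence $\eta$ has finite width (resp.\ decays).
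\end{proof}

\section{Complexes of groups and Artin groups}
\label{sec:Artin}

\begin{rem}
\label{rem:polyhedral}
The second barycentric subdivision of a piecewise Euclidean or piecewise hyperbolic polyhedral complex with finitely many shapes is a simplicial complex with finitely many shapes and with the same metric \cite[I.7]{BH}. It is preserved by cellular isometries. Thus Theorem~\ref{thm:main} applies also to countable CAT(0) polyhedral complexes with finitely many shapes, with point stabilisers in place of vertex stabilisers.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor:complex}]
The fundamental group $G$ is generated by the finitely many local groups together with finitely many other elements, so it is countable. By \cite[Thm~III.$\mathcal C$.4.17]{BH}, a nonpositively curved complex of groups is developable, and its simply connected development $X$ is CAT(0). The complex $X$ has finitely many orbits of cells, so it is countable and has finitely many shapes. The local groups embed in $G$, and their conjugates are the point stabilisers. It remains to apply Remark~\ref{rem:polyhedral}.
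\end{proof}

Let $G$ be a Garside group, possibly of infinite type, with positive monoid $M$ and Garside element $\Delta$. We will only use the following standard properties (see \cite{DDGKM}). The order on $G$ in which $u\leq v$ means $u^{-1}v\in M$ is a lattice order, $\Delta$ normalises $M$, and the interval $[1,\Delta]$ generates~$G$. We say that $G$ has \emph{finite height} if the chains in $[1,\Delta]$ have bounded cardinality.

\begin{cor}
\label{cor:Garside}
Each countable Garside group of finite height is exact.
\end{cor}

\begin{proof}
Set $v+1=v\Delta$. This is an order automorphism because $\Delta$ normalises $M$, and $v\leq v+1$ because $\Delta\in M$. For $a\in[1,\Delta]$ we have $a\in M$ and $a^{-1}\in M\Delta^{-1}$. Hence for all $u,v\in G$ there is $k$ with $u^{-1}v\in M\Delta^{-k}$, which means that $u\leq v+k$. Each interval $[v,v+1]$ is a translate of $[1,\Delta]$. Thus $G$ is a Garside lattice of finite height. The left multiplication is a free action of $G$ on this lattice by automorphisms, so Theorem~\ref{thm:main} applies.
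\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Artin}]
(a) Exactness is preserved by direct products, so we can assume that the Artin group $A$ is irreducible. By \cite[Thms~A--C]{MS}, the group $A$ embeds in a Garside group $G$ of infinite type. The poset $[1,\Delta]$ of $G$ is the interval between $1$ and a Coxeter element in a crystallographic group, taken with respect to a weighted generating set with finitely many distinct positive weights. Crystallographic groups are countable, so $G$ is countable. Along a chain in $[1,\Delta]$, the weighted length increases at each step by at least the smallest weight, and it never exceeds the weighted length of the Coxeter element. Hence $G$ has finite height. By Corollary~\ref{cor:Garside}, the group $G$ is exact, and so is $A$.

(b) The Deligne complex of $A$, with the Moussong metric, is a piecewise Euclidean complex on which $A$ acts by cellular isometries with finitely many orbits of cells. Its point stabilisers are isomorphic to Artin groups of spherical type \cite{CD}. These are Garside groups with $[1,\Delta]$ finite \cite{BS}, so they are exact by Corollary~\ref{cor:Garside}. (Their exactness was already known from their linearity and \cite{GHW}.) By Remark~\ref{rem:polyhedral}, the group $A$ is exact.
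\end{proof}

\end{document}
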